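# Real-analyticity and critical behaviour of analytic capacity for conformal Cantor sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the analytic capacity of Cantor sets generated by finitely many conformal contractions. This class includes the corner Cantor sets and the disconnected quadratic Julia sets. We prove that, as a function of the contractions, the capacity is locally the product of $\sqrt{(\dim-1)_+}$ and a positive real-analytic function. In dimension exactly one, we expand the capacity of the $n$-th generation to all orders and show that the initial set enters only through a shift of $n$. The proofs rest on an exact renormalisation of the Szegő and Garabedian kernels.

## 1 Introduction

### Definitions and results

The analytic capacity of a compact set $F\subset\mathbb C$ is $\gamma(F)=\sup|f'(\infty)|$. The supremum runs over the functions $f$ that are holomorphic and bounded by $1$ outside $F$, and $f'(\infty)=\lim_{z\to\infty}z(f(z)-f(\infty))$. A compact set is called *full* if its complement is connected. Filling in the holes of a set does not change its capacity.

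A conformal Cantor set is obtained by replacing a domain with finitely many smaller conformal copies of itself and repeating this indefinitely. Its capacity is positive exactly when its Hausdorff dimension exceeds one. The delicate case is dimension one, which was settled by Garnett [Gar70] and Ivanov for the four-corner set and is covered in general by David's theorem [Dav98].

The size of the capacity is harder to determine. Mateu, Tolsa and Verdera [MTV03] found its order of magnitude for corner Cantor sets. In particular, the $n$-th generation of the four-corner set has capacity comparable to $n^{-1/2}$. Tolsa [Tol03] then characterised $\gamma$, up to constants, in terms of Melnikov's curvature of measures [Mel95]. Further classes of Cantor sets were treated recently in [CDD26] and [JMMR26].

Estimates up to constants do not show how $\gamma$ varies with the set. For Hausdorff dimension, this question is answered by Ruelle's theorem [Rue82]: the dimension of a conformal repeller is real-analytic in the parameters. For analytic capacity, Pouliasis, Ransford and Younsi [PRY19] proved that $\log\gamma$ is harmonic under holomorphic deformations that are conformal outside the set. Under a general holomorphic motion, however, $\gamma$ can be discontinuous, as Ransford, Younsi and Ai [RYA20] showed. Unions of finitely many discs are more tractable, see [Mel95, YR13] and the preprint [Sub26], where the Szegő kernel is shown to be real-analytic in the radii. We know of no earlier result that gives even continuity of $\gamma$ along the family of corner Cantor sets.

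We prove the analogue of Ruelle's theorem for analytic capacity, and we describe the singularity at dimension one to all orders.

**Assumptions.** Let $D_0\subset\mathbb C$ be a bounded simply connected domain and let $N\ge2$. A *system* is a tuple $\Phi=(\phi_1,\dots,\phi_N)$ of injective holomorphic maps on $D_0$ whose images have pairwise disjoint closures contained in $D_0$. Put
$$\Phi B=\bigcup_j\phi_j(B),\qquad K=\bigcap_n\Phi^nD_0,\qquad \delta=\dim_HK.$$
For a word $w=w_1\dots w_n$ of length $|w|=n$, let $\phi_w=\phi_{w_1}\circ\dots\circ\phi_{w_n}$ and $K_w=\phi_w(K)$.

A family of systems $(\Phi_t)_{t\in\Theta}$, with $\Theta\subset\mathbb R^d$ open, is *analytic* if each map $(t,z)\mapsto\phi_{j,t}(z)$ extends holomorphically to a neighbourhood of $\Theta\times D_0$ in $\mathbb C^{d+1}$. We then write $K_t$ and $\delta(t)$.

Our first theorem concerns sets of positive capacity.

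**Theorem 1.** *For an analytic family, the function $t\mapsto\gamma(K_t)$ is continuous on $\Theta$ and real-analytic on the open set $\{\delta(t)>1\}$. Moreover, for each system with $\delta>1$ there is $\theta<1$ such that*
$$\gamma(\Phi^nB)=\gamma(K)+O(\theta^n)$$
*for every full compact set $B$ with $K\subset B\subset D_0$.*

Two constants govern the case $\delta=1$. The first is the Lyapunov exponent $\chi=-P'(1)>0$, where
$$P(s)=\lim_{n\to\infty}\frac1n\log\sum_{|w|=n}|\phi_w'(z)|^s\qquad(z\in K)$$
is the pressure. For the second, let $\mu$ be the probability measure on $K$ with $\mu(\phi_j(E))=\int_E|\phi_j'|\,d\mu$. Let $c(z_1,z_2,z_3)$ be the inverse radius of the circle through three points, and let $c_n^2$ be the integral of $c^2$ with respect to $\mu^{\otimes3}$ over the triples not contained in a single $K_w$ with $|w|=n$. Lemma 10 below shows that the limit
$$\kappa=\lim_{n\to\infty}c_n^2/n\tag{1}$$
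exists and lies in $(0,\infty)$.

**Theorem 2.** *Consider an analytic family with $\delta(t_0)=1$. There is a positive real-analytic function $\alpha$ on a neighbourhood of $t_0$ such that*
$$\gamma(K_t)=\alpha(t)\sqrt{(\delta(t)-1)_+},\qquad\alpha(t_0)=\sqrt{6\chi/\kappa}.$$

**Theorem 3.** *Consider a system with $\delta=1$. There are a real number $b$ and polynomials $q_1,q_2,\dots$, depending only on the system, with the following property. For every full compact set $B\subset D_0$ with $\gamma(B)>0$, there is $\tau(B)\in\mathbb R$ such that, for every $m\ge0$,*
$$\frac1{\gamma(\Phi^nB)^2}=\frac\kappa3\,\nu+b\log\nu+\sum_{j=1}^m\frac{q_j(\log\nu)}{\nu^j}+o(n^{-m}),\qquad\nu=n+\tau(B).$$

**Comments on the constants.** The number $b$ and the polynomials $q_j$ are determined by the recursion (11). We make no claim about the sign or the vanishing of $b$. If the $\phi_j$ are similarities, scaling gives $c_n^2=nc_1^2$, so that $\kappa=c_1^2$.

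**Comments on the method.** We encode a compact set by a form for which applying $\Phi$ becomes a linear fractional map. This extends Melnikov's discrete approach [Mel95]. It is a version of multiple scattering, or of the sewing of free fermions [Seg04], and the boundary condition we use is familiar from the Ising model [HS13]. The main step is to prove that the fixed point attached to $K$ is attracting when $\delta>1$. The zooming argument used there is modelled on the work of Kusuoka [Kus89] and Hino [Hin08] on the martingale dimension of fractals.

### Illustration of the assumptions

*Corner Cantor sets.* For $0<\lambda<1/2$, take the four maps $z\mapsto\lambda z+(1-\lambda)a$ with $a\in\{0,1,i,1+i\}$, defined on a square slightly larger than the unit square. Then $\delta=\log4/\log(1/\lambda)$. By Theorems 1 and 2, $\gamma(K_\lambda)^2$ agrees on $[1/4,1/2)$ with a function that is real-analytic on a larger open interval. This function has a simple zero at $1/4$, with derivative $24/\kappa$.

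For $\lambda=1/4$ and $B$ the unit square, Theorem 3 is an expansion for the generations of the four-corner set. To express $\kappa$ in this case, let $Y,Y'$ be independent copies of $\sum_{k\ge0}4^{-k}\epsilon_k$, where the $\epsilon_k$ are independent and uniform on $\{\pm1,\pm i\}$. Then
$$\kappa=\frac{64}3\left(\mathbb E|h(Y)|^2+\operatorname{Re}\mathbb E\,\frac{h(Y)-h(Y')}{\bar Y-\bar Y'}\right),\qquad h(z)=\sum_{\epsilon\in\{-1,\pm i\}}\mathbb E\,\frac1{4(1-\epsilon)+z-Y}.\tag{2}$$

*Julia sets.* Let $c_0$ lie outside the Mandelbrot set, and let $G$ be the Green function of the Julia set of $z^2+c_0$. Take $D_0=\{G<R\}$ with $G(0)<R<2G(0)$. For $c$ near $c_0$, the branches $\pm\sqrt{z-c}$ form an analytic family whose limit set is the Julia set $J_c$. Hence $\gamma(J_c)$ is continuous outside the Mandelbrot set, and real-analytic wherever $\dim_HJ_c\ne1$.

**Overview of the article.** Section 2 attaches a form to each compact set, and Section 3 describes how a system acts on these forms. Theorem 1 is proved in Section 4. Section 5 derives Theorems 2 and 3 from two lemmas, which are proved in Section 6. Formula (2) is verified in Section 7.

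## 2 The form of a compact set

All statements are local in $t$. We therefore fix $t_0$, a closed Jordan domain $F_0$ and Jordan domains $D_1,D_2,D$, all with analytic boundaries, such that
$$\overline{\Phi_{t_0}D_0}\subset\operatorname{int}F_0,\qquad F_0\subset D_1\Subset D_2\Subset D\Subset D_0.$$
After shrinking $\Theta$, we have $\Phi_t\bar D\subset\operatorname{int}F_0$ for all $t$. Put $\Gamma=\partial D_2$.

Let $X=H^\infty(D)$ with the supremum norm $\|\cdot\|$, and write $|u|_\Gamma=\max_\Gamma|u|$. By Montel's theorem, closed balls of $X$ are compact for $|\cdot|_\Gamma$. We also write $k_z(\zeta)=1/(z-\zeta)$.

Let $\mathcal T$ be the real Banach space of bounded forms $T:X\times X\to\mathbb C$ that are real-linear in the first variable, complex-linear in the second, and have antisymmetric imaginary part. The map $T\mapsto\omega=\operatorname{Im}T$ identifies $\mathcal T$ with the space of bounded antisymmetric real-bilinear forms, because $T(u,u')=\omega(u,iu')+i\omega(u,u')$. The *energy* of $T$ is the real symmetric form
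$$e(u,u')=T(u,u')+T(u',u),\qquad e(u)=e(u,u).$$

Call a set $F$ *regular* if it is a finite union of disjoint closed Jordan domains with analytic boundaries. Orient $\partial F$ counterclockwise and put $\mathbf n=dz/(i|dz|)$. On $L^2(\partial F,|dz|/2\pi)$, the map $Jf=\overline{f\mathbf n}$ is an antiunitary involution, and
$$\frac1{2\pi i}\int_{\partial F}f_1f_2\,dz=\langle f_1,Jf_2\rangle.$$
Let $H$ be the Hardy space of functions holomorphic outside $F$ and vanishing at infinity, and let $Q$ be the orthogonal projection onto $H^\perp$. We need three classical facts about the Szegő and Garabedian kernels, see [Gar49], [Bel92] and [YR13].

- **(G1)** $H^\perp=JH$.
- **(G2)** The function $g=Q1$ is holomorphic and zero-free outside $F$. It satisfies $g(\infty)=1$ and $\|g\|_2^2=\gamma(F)$.
- **(G3)** For $z\in\mathbb C\setminus F$, let $f_z$ be the Ahlfors function, which maximises $f'(z)>0$ among holomorphic functions bounded by $1$ outside $F$. Then $\|Qk_z\|_2^2=f_z'(z)$ and $JQk_z=-f_z\,Qk_z$.

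For $u$ holomorphic near $F$, set $\psi_u=Qu+JQu$. By (G1), this is the unique function such that
$$v_u:=\psi_u-u\in H,\qquad J\psi_u=\psi_u.\tag{3}$$
The second condition says that $\psi_u^2\,dz/i\ge0$ on $\partial F$. For regular $F\subset D_1$, define
$$T_F(u,u')=\frac1{2\pi i}\int_{\partial F}\psi_uu'\,dz.$$
The integrals of $uu'$ and $v_uv_{u'}$ vanish. Therefore
$$T_F(u,u')+T_F(u',u)=\frac1{2\pi i}\int_{\partial F}\psi_u\psi_{u'}\,dz=\langle\psi_u,\psi_{u'}\rangle,$$
and this number is real by symmetry. Thus $T_F\in\mathcal T$ and $e_F(u)=2\|Qu\|_2^2$. This energy is positive definite: if $u\in X$ belongs to $H$, it extends to an entire function vanishing at infinity.

**Proposition 4.** *The definitions of $T_F$ and $\psi_u=\psi_u^F=u+v_u$ extend to all non-empty full compact sets $F\subset D_1$, with $v_u$ holomorphic outside $F$ and zero at infinity. The following hold, with $C$ independent of $F$.*

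*(a) $T_F(u,u')=\frac1{2\pi i}\int_\Gamma\psi_uu'\,dz$ and $e_F(u,u')=\frac1{2\pi i}\int_\Gamma\psi_u\psi_{u'}\,dz$. Moreover $T_F(1,1)=\gamma(F)$.*

*(b) $|T_F(u,u')|\le C\gamma(F)|u|_\Gamma|u'|_\Gamma$.*

*(c) $e_F\ge0$. If $M^{-1}\le|u|\le M$ on $D$, then $e_F(u)^{1/2}\ge M^{-1}\gamma(F)^{1/2}(1-CM^2\gamma(F))$.*

*(d) There is a real measure $m_{u,u'}$ on $F$, of total variation at most $(e_F(u)e_F(u'))^{1/2}$, such that $\psi_u(z)\psi_{u'}(z)-\int k_z\,dm_{u,u'}$ extends holomorphically to $D$.*

*(e) If full compact sets $F_n\supset F$ converge to $F$ in the Hausdorff metric, then $T_{F_n}\to T_F$ in norm. If the $F_n$ are regular and $u_n\to u$ in $X$, then $\psi^{F_n}_{u_n}\to\psi^F_u$ locally uniformly on $D\setminus F$.*

*Proof.* First let $F$ be regular, and write $\gamma=\gamma(F)$. Part (a) follows from Cauchy's theorem and (G2). Part (d) is Cauchy's formula, with $dm_{u,u'}=\psi_u\overline{\psi_{u'}}\,|dz|/2\pi$.

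Fix a smooth Jordan curve $\Gamma'\subset D_2$ surrounding $\bar D_1$. Cauchy's formula and (G2) give $|g^2-1|+|g\,Jg|\le C\gamma$ on and outside $\Gamma'$. It follows that $|g-1|\le C\gamma$ there. Indeed, for small $\gamma$ the function $g$ is the principal square root of $g^2$, and otherwise it suffices that $g$ is bounded. Since $g$ has no zeros, Harnack's inequality gives $|g|\ge1/C$ on $\Gamma$. In particular $|Jg|_\Gamma\le C\gamma$.

For $z\in\Gamma$ we have
$$\frac1{2\pi i}\int_{\partial F}g\psi_uk_z\,d\zeta=g(z)v_u(z)+\frac1{2\pi i}\int_{\Gamma'}(g-1)uk_z\,d\zeta.$$
Hence $|v_u|_\Gamma\le C(\gamma^{1/2}e_F(u)^{1/2}+\gamma|u|_\Gamma)$. By (a), we also have $e_F(u)\le C|u|_\Gamma|v_u|_\Gamma$. Together these give
$$|v_u|_\Gamma\le C\gamma|u|_\Gamma,\tag{4}$$
which proves (b). For (c), note that $(Jg)'(\infty)=\|g\|_2^2=\gamma$. Moving the contour to $\Gamma$ and using (4), we find
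$$\frac1{2\pi i}\int_{\partial F}\frac{\psi_u\,Jg}{u}\,dz=\gamma+O(M^2\gamma^2).$$
The left side has modulus at most $M(\gamma\, e_F(u))^{1/2}$, and (c) follows.

Now let $F$ be full, and take regular sets $F_n\supset F$ converging to $F$. We show that $T_{F_n}$ converges. The underlying convergence of kernels is due to Suita [Sui73] and Smith [Smi74], and we include the argument. If $\gamma(F)=0$, then $T_{F_n}\to0$ by (b) and outer regularity of $\gamma$.

Suppose that $\gamma(F)>0$. The Ahlfors functions of $F_n$ converge to those of $F$, because the latter are unique [Fis69]. The kernel
$$(JQk_z)(z')=\langle Qk_{z'},Qk_z\rangle$$
is holomorphic in $z'$ and antiholomorphic in $z$. By (G3), it is locally bounded uniformly in $n$ and converges on the diagonal. Such a kernel is determined by its diagonal, so it converges locally uniformly. By (G3) again, $Qk_z$ converges away from the zeros of the limiting Ahlfors function.

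Consequently $T_{F_n}(u,u')$ converges whenever $u$ is a complex linear combination of functions $k_z$ with $z\notin\bar D$. These combinations are dense for $|\cdot|_\Gamma$ by Runge's theorem. Norm convergence now follows from (b) and the compactness of the unit ball for $|\cdot|_\Gamma$. Interlacing two sequences shows that the limit depends only on $F$. We call it $T_F$.

For $z\notin\bar D$, we have $v^{F_n}_{u_n}(z)=T_{F_n}(u_n,k_z)$, and this converges. By (4), (d) and the maximum principle, the functions $v_{u_n}^{F_n}$ are locally bounded off $F$. Vitali's theorem gives their local uniform convergence. Properties (a) to (d) pass to the limit, using weak subsequential limits of the measures for (d). A diagonal argument extends the first assertion of (e) to non-regular $F_n$. ∎

## 3 Conformal systems and the renormalisation map

We first collect some standard properties of systems. Put $r_w=\sup_D|\phi_w'|$. By the Schwarz lemma, $r_w$ decays exponentially in $|w|$. By Koebe's theorems,
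$$|\phi_w'|\asymp r_w\text{ on }D,\qquad\operatorname{diam}\phi_w(D)\le Cr_w,\qquad\operatorname{dist}(\phi_w(D),K\setminus K_w)\ge r_w/C.\tag{5}$$
We use the following results from thermodynamic formalism [Bow75, Bow79, Rue82].

- **(T1)** The pressure $P(t,s)$ is real-analytic, $\partial_sP<0$, and $P(t,\delta(t))=0$.
- **(T2)** The operator $\mathcal Pf=\sum_j|\phi_j'|\,f\circ\phi_j$ on $C(K)$ has a probability eigenmeasure $\mu$ with eigenvalue $e^{P(1)}$. There is a continuous function $\varrho$ such that $e^{-nP(1)}\mathcal P^nf\to\varrho\int f\,d\mu$ uniformly, for every $f\in C(K)$.
- **(T3)** If $\delta=1$, then $\mu(K_w)\asymp r_w$, the measure $\mu$ is comparable to length on $K$, and discs of radius $r$ have measure at most $Cr$.

If $\delta=1$, then $K$ is purely unrectifiable. Otherwise it meets a rectifiable curve in positive length. At a density point where the curve has a tangent, $K$ then contains chains of diameter comparable to $r$ with steps $o(r)$, which contradicts (5). A purely unrectifiable compact set of finite positive length has zero analytic capacity [Dav98], and its length measure has infinite curvature [Lég99]. Together with the classical cases $\delta\ne1$, this gives
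$$\gamma(K)>0\iff\delta>1,\qquad\text{and}\qquad c_n^2\to\infty\ \text{ if }\delta=1.\tag{6}$$

We now define the renormalisation map. Choose square roots of the $\phi_j'$, and set
$$C_ju=\sqrt{\phi_j'}\;u\circ\phi_j,\qquad s_{jk}(z,\zeta)=\frac{\sqrt{\phi_j'(z)}\sqrt{\phi_k'(\zeta)}}{\phi_j(z)-\phi_k(\zeta)}-\frac{\mathbf 1_{j=k}}{z-\zeta}.$$
The kernels $s_{jk}$ are holomorphic on $D_0\times D_0$ and satisfy $s_{jk}(z,\zeta)=-s_{kj}(\zeta,z)$. For $T\in\mathcal T$ and $u\in X$, consider the equations
$$u_j(z)=C_ju(z)+\sum_kT\big(u_k,s_{jk}(z,\cdot)\big),\qquad1\le j\le N.\tag{7}$$
The sum defines a real-linear operator $S_T$ on $X^N$, which is compact by Montel's theorem. We call $T$ *admissible* if $I-S_T$ is invertible. In that case we write $u_j=A_ju$ for the solution and define
$$\mathcal RT(u,u')=\sum_jT(A_ju,C_ju').$$
The maps $A_j$ are real-linear and satisfy $\|A_ju\|\le C|u|_\Gamma$.

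We also need the involution $\sigma T(u,u')=-T(iu,iu')$ of $\mathcal T$. Its fixed points are the antisymmetric complex-bilinear forms, and $\sigma T(1,1)=-T(1,1)$.

**Lemma 5.**

*(a) The admissible pairs $(t,T)$ form an open set, on which $\mathcal R_tT$ is real-analytic with values in $\mathcal T$. The zero form is admissible, and so is every form with positive definite energy.*

*(b) The energy of $\mathcal RT$ is $\sum_je(A_j\cdot,A_j\cdot)$. On imaginary parts, the derivative of $\mathcal R$ at $T$ is $\beta\mapsto\sum_j\beta(A_j\cdot,A_j\cdot)$.*

*(c) $\mathcal R$ commutes with $\sigma$.*

*(d) Near $0$, the iterate $\mathcal R^n$ is the renormalisation map of the system $(\phi_w)_{|w|=n}$.*

*Proof.* For two tuples $\mathbf v,\tilde{\mathbf v}$ of complex-linear functionals on $X$, put
$$[\mathbf v,\tilde{\mathbf v}]=\sum_{j,k}v_j\big(z\mapsto\tilde v_k(s_{jk}(z,\cdot))\big).$$
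Each $s_{jk}$ is a uniform limit of polynomials on $\bar D\times\bar D$, so the two functionals can be applied in either order. The bracket is therefore antisymmetric.

Suppose that $(u_j)$ solves (7) with $u=0$, and let $v_j=T(u_j,\cdot)$. Then $\sum_je(u_j)=2[\mathbf v,\mathbf v]=0$. If $e$ is positive definite, the Fredholm alternative shows that $T$ is admissible. Openness and analyticity hold because $C_j$ and $s_{jk}$ extend holomorphically to complex $t$, and inversion of operators is analytic.

Let $T$ and $\tilde T$ be admissible, and put $v_j=T(A_ju,\cdot)$ and $\tilde v_j=\tilde T(\tilde A_ju',\cdot)$. Applying $v_j$ to the equation for $\tilde A_ju'$ and summing gives
$$\sum_jT(A_ju,\tilde A_ju')=\mathcal RT(u,u')+[\mathbf v,\tilde{\mathbf v}].$$
Add the same identity with the roles exchanged. The brackets cancel, and
$$\mathcal RT(u,u')+\mathcal R\tilde T(u',u)=\sum_j\big(T(A_ju,\tilde A_ju')+\tilde T(\tilde A_ju',A_ju)\big).$$
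For $\tilde T=T$, this shows that $\mathcal RT\in\mathcal T$ and gives its energy. In general, taking imaginary parts yields
$$\operatorname{Im}(\mathcal RT-\mathcal R\tilde T)=\sum_j\operatorname{Im}(T-\tilde T)(A_j\cdot,\tilde A_j\cdot),$$
which gives the derivative. This proves (a) and (b).

For (c), observe that if $(u_j)$ solves (7) for $(T,iu)$, then $(-iu_j)$ solves it for $(\sigma T,u)$.

For (d), choose the square roots of $\phi_w'$ by the chain rule. For words $w,w'$ of equal length,
$$s_{jw,kw'}(z,\zeta)=\mathbf 1_{j=k}\,s_{ww'}(z,\zeta)+\sqrt{\phi_w'(z)}\sqrt{\phi_{w'}'(\zeta)}\;s_{jk}(\phi_w(z),\phi_{w'}(\zeta)).$$
By this identity, the equations (7) for $\mathcal R^nT$, combined with the equations for $T$ and words of length $n$, give the equations for $T$ and words of length $n+1$. Induction completes the proof. ∎

**Proposition 6.** *Let $F\subset D_1$ be full and compact, and suppose that $T_F$ is admissible. Then $T_{\Phi F}=\mathcal RT_F$, and*
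$$\sqrt{\phi_j'}\;\psi_u^{\Phi F}\circ\phi_j=\psi^F_{A_ju}.\tag{8}$$

*Proof.* Suppose first that $F$ is regular, and write $\psi=\psi_u^{\Phi F}$. The condition $\psi^2dz/i\ge0$ is conformally invariant. By (3), the left side of (8) therefore equals $\psi^F_{u_j}$, where $u_j$ is its Cauchy integral over $\partial D$. Cauchy's formula and a change of variables give
$$\psi(z)=u(z)+\sum_k\frac1{2\pi i}\int_{\partial F}\frac{\sqrt{\phi_k'(\zeta)}\;\psi^F_{u_k}(\zeta)}{z-\phi_k(\zeta)}\,d\zeta.$$
Evaluate this at $\phi_j(z)$, multiply by $\sqrt{\phi_j'(z)}$, and subtract $v^F_{u_j}(z)=\frac1{2\pi i}\int_{\partial F}\psi^F_{u_j}k_z\,d\zeta$. The result is (7), so $u_j=A_ju$. The same change of variables gives $T_{\Phi F}(u,u')=\sum_jT_F(u_j,C_ju')$.

The general case follows from Proposition 4(e), since admissibility is an open condition. ∎

## 4 Proof of Theorem 1

Suppose that $\delta(t_0)>1$, and drop $t_0$ from the notation. We need two lemmas, whose proofs close this section.

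**Lemma 7.** *(a) If $\psi$ is holomorphic on $D\setminus K$ and $\psi^2$ extends holomorphically to $D$, then so does $\psi$.*

*(b) The energy $e=e_K$ is positive definite.*

It follows that $T_K$ is admissible. By Proposition 6, it is a fixed point of $\mathcal R$.

**Lemma 8.** *The derivative of $\mathcal R$ at $T_K$ has spectral radius less than one.*

By Lemma 8, we can choose an equivalent norm and a small closed ball $\mathcal B$ around $T_K$ such that $\mathcal R_t$ is a contraction of $\mathcal B$ for all $t$ near $t_0$. Its fixed point $T(t)\in\mathcal B$ is real-analytic in $t$, by the implicit function theorem.

It remains to identify $T(t)$. By Proposition 4(e), there is $n$ such that $T_{\Phi^nF_0}$ lies in the interior of $\mathcal B$. Forms of regular sets are admissible, so $T_{\Phi_t^nF_0}=\mathcal R_t^nT_{F_0}$ is continuous in $t$. It therefore lies in $\mathcal B$ for $t$ near $t_0$. Its further iterates converge to $T(t)$, and by Proposition 4(e) they also converge to $T_{K_t}$. Hence
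$$\gamma(K_t)=T(t)(1,1),$$
which is real-analytic.

If $B\supset K$, then $T_{\Phi^nB}\to T_K$. This orbit enters $\mathcal B$, and from then on it converges exponentially fast.

Finally, $t\mapsto\gamma(K_t)$ is upper semicontinuous by outer regularity. It is thus continuous wherever it vanishes, which by (6) covers all points with $\delta(t)\le1$. ∎

*Proof of Lemma 7.* (a) We may assume $\psi\not\equiv0$. Let $z\in K$. Choose $w$ with $z\in K_w$, so long that the extension of $\psi^2$ has no zero in $\phi_w(\bar D)\setminus\{z\}$. Along $\phi_w(\partial D)$, the function $\psi^2$ has even winding number. So it has a holomorphic square root in $\phi_w(D)$. This root equals $\psi$ or $-\psi$ on the connected set $\phi_w(D)\setminus K$.

(b) Suppose that $e(u)=0$ and $u\not\equiv0$. By Proposition 4(d), both $\psi_u^2$ and $\psi_u\psi_1$ extend holomorphically to $D$. By (a), $v_u$ is entire, so $v_u=0$ and $\psi_u=u$. Thus $\psi_1$ is meromorphic in $D$, with finitely many poles.

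For all $u',u''\in X$, Proposition 4(d) gives
$$m_{u',u''}(K_w)=\frac1{2\pi i}\int_{\phi_w(\Gamma)}\psi_{u'}\psi_{u''}\,dz.\tag{9}$$
Hence $m_{1,1}(K_w)=0$ whenever $K_w$ contains no pole, and $m_{1,1}$ is a finite sum of atoms. The poles of $\psi_1^2$ are then simple. A square has no simple poles, so $\psi_1$ is holomorphic in $D$. This gives $\gamma(K)=T_K(1,1)=0$, contradicting (6). ∎

*Proof of Lemma 8.* Let $\mathcal M\beta=\sum_j\beta(A_j\cdot,A_j\cdot)$ be the derivative, and put $A_w=A_{w_n}\cdots A_{w_1}$. The operator $\mathcal M$ is compact, by the bound $\|A_ju\|\le C|u|_\Gamma$ and the Arzelà–Ascoli theorem. By Lemma 5(b), $\sum_{|w|=n}e(A_wu)=e(u)$.

*Step 1: an inequality of Doeblin–Fortet type.* We claim that
$$\sum_j\|A_ju\|^2\le\tfrac12\|u\|^2+Ce(u).$$
Otherwise there are unit vectors $u_n$ with $e(u_n)\to0$ and $\sum_j\|A_ju_n\|^2>1/2$. A subsequence converges for $|\cdot|_\Gamma$. Its limit has zero energy, so it is zero. Then $A_ju_n\to0$ along this subsequence, which is a contradiction. Iterating the claim gives
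$$\sum_{|w|=n}\|A_wu\|^2\le2^{-n}\|u\|^2+C_0\,e(u).\tag{10}$$

In particular, the powers of $\mathcal M$ are bounded. It thus suffices to exclude an equation $\mathcal M\beta=\lambda\beta$ with $|\lambda|=1$, where $\beta\ne0$ is a complex-valued antisymmetric real-bilinear form. For such a form, (10) gives $|\beta(u,u')|^2\le Ce(u)e(u')$. Normalise $\beta$ so that the best constant is $1$. Adding a real multiple of $u$ to $u'$ does not change $\beta(u,u')$, so in fact
$$|\beta(u,u')|^2\le e(u)e(u')-e(u,u')^2.$$
Define the deficit $\Delta(u,u')=e(u)+e(u')-2|\beta(u,u')|$. It is non-negative, and it can vanish only if $e(u)=e(u')$ and $e(u,u')=0$. The triangle inequality gives
$$\sum_{|w|=n}\Delta(A_wu,A_wu')\le\Delta(u,u').$$

*Step 2: some non-zero pair has zero deficit.* Given $\varepsilon>0$, choose $u,u'$ with $e(u)+e(u')=1$ and $\Delta(u,u')\le\varepsilon$. For large $n$, (10) yields
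$$\sum_{|w|=n}\Big(\|A_wu\|^2+\|A_wu'\|^2+\varepsilon^{-1}\Delta(A_wu,A_wu')\Big)\le(C_0+2)\sum_{|w|=n}\big(e(A_wu)+e(A_wu')\big).$$
The corresponding inequality between single terms holds for at least one $w$ of non-zero energy. Rescale that pair to have total energy one. Its squared norms are then at most $C_0+2$, and its deficit is at most $(C_0+2)\varepsilon$. Let $\varepsilon\to0$ and extract a limit for $|\cdot|_\Gamma$. Both $e$ and $\beta$ are continuous for this norm, so we obtain $u,u'$ with $e(u)+e(u')=1$ and $\Delta(u,u')=0$.

*Step 3: there is no such pair.* All the pairs $(A_wu,A_wu')$ have zero deficit. By (8) and (9), $m_{u,u'}(K_w)=e(A_wu,A_wu')$, and similarly for $m_{u,u}$ and $m_{u',u'}$. Hence $m_{u,u}=m_{u',u'}$ and $m_{u,u'}=0$.

By Proposition 4(d), both functions $(\psi_u\pm i\psi_{u'})^2$ extend holomorphically to $D$. By Lemma 7(a), so do $\psi_u$ and $\psi_{u'}$. Proposition 4(a) now gives $e(u)=e(u')=0$, a contradiction. ∎

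## 5 Proofs of Theorem 2 and Theorem 3

In this section $\delta=\delta(t_0)=1$. The derivative of $\mathcal R$ at zero is $\mathcal LT=\sum_jT(C_j\cdot,C_j\cdot)$. It fixes the form
$$W_1(u,u')=\int\bar u\,u'\,d\mu.$$

**Lemma 9.** *There are $\theta<1$ and a bounded linear functional $\ell$ on $\mathcal T$, with $\ell(W_1)=1$, such that*
$$\|\mathcal L^nT-\ell(T)W_1\|\le C\theta^n\|T\|.$$
*Moreover, $\ell(T_F)\ge\gamma(F)/C$ for every full compact set $F\subset D_1$ of sufficiently small capacity.*

Since $\mathcal L$ commutes with $\sigma$ and $\sigma W_1=-W_1$, we have $\ell\circ\sigma=-\ell$. We look for formal power series $W(x)=\sum_{j\ge1}x^jW_j$ and $p(x)=x+\sum_{j\ge2}p_jx^j$ such that
$$\mathcal R(W(x))=W(p(x)),\qquad\ell(W(x))=x.\tag{11}$$
At order $j\ge2$, this prescribes $(I-\mathcal L)W_j+p_jW_1$ in terms of lower coefficients, and requires $W_j\in\ker\ell$. By Lemma 9, there is exactly one solution. The pair $(\sigma W(-x),-p(-x))$ is also a solution. Hence $p$ is odd and $\sigma W_j=(-1)^jW_j$.

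**Lemma 10.** *We have $c_n^2=-6p_3n+O(1)$ and $p_3<0$. In particular, (1) holds with $\kappa=-6p_3$.*

Both lemmas are proved in Section 6.

*Proof of Theorem 2.* We make a Lyapunov–Schmidt reduction. By Lemma 9 and the implicit function theorem, the equations
$$\mathcal R_tT-T=\eta\,W_1,\qquad\ell(T)=x$$
have a unique small solution $(T(t,x),\eta(t,x))$ for $(t,x)$ near $(t_0,0)$, and this solution is real-analytic. Uniqueness gives $T(t,0)=0$, $T(t,-x)=\sigma T(t,x)$ and $\eta(t,-x)=-\eta(t,x)$. We may therefore write
$$\eta(t,x)=x\,G(t,x^2),\qquad T(t,x)(1,1)=x\,M(t,x^2),$$
with $G(t,y)$ and $M(t,y)$ real-analytic. At $t=t_0$, the equations agree with (11) up to order three. Thus
$$G(t_0,0)=0,\qquad\partial_yG(t_0,0)=-\kappa/6,\qquad M(t_0,0)=1.$$

We next compute $G(t,0)$. For $t$ near $t_0$, the derivative $\mathcal L_t$ of $\mathcal R_t$ at zero has exactly one eigenvalue near $1$. It is simple, and it has a left eigenvector $\ell_t$ that is analytic in $t$, with $\ell_{t_0}=\ell$. By (T2), the form $\int\bar uu'\,d\mu_t$ is an eigenvector of $\mathcal L_t$ with eigenvalue $e^{P(t,1)}$, so this is the eigenvalue in question. Differentiate the equations at $x=0$ and apply $\ell_t$ to get
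$$\big(e^{P(t,1)}-1\big)\,\ell_t\big(\partial_xT(t,0)\big)=G(t,0)\,\ell_t(W_1).$$
Both values of $\ell_t$ equal $1$ at $t_0$. By (T1), it follows that $G(t,0)=(\delta(t)-1)G_0(t)$, where $G_0$ is real-analytic and $G_0(t_0)=\chi$.

Write $G(t,y)=G(t,0)-yG_1(t,y)$, so that $G_1(t_0,0)=\kappa/6$. The equation $G(t,y)=0$ has a unique small solution $y(t)$. It is real-analytic and satisfies
$$y(t)=(\delta(t)-1)\,\frac{G_0(t)}{G_1(t,y(t))}.$$

By Theorem 1, (6) and Proposition 4(b), $T_{K_t}\to0$ as $t\to t_0$. This form is a fixed point of $\mathcal R_t$, so it equals $T(t,x)$ for some small $x$ with $\eta(t,x)=0$. If $\delta(t)>1$, then $\gamma(K_t)>0$. Hence $x\ne0$, so that $x^2=y(t)$ and
$$\gamma(K_t)^2=y(t)\,M(t,y(t))^2.$$
If $\delta(t)\le1$, then $\gamma(K_t)=0$. The theorem follows, with $\alpha(t)=M(t,y(t))\sqrt{G_0(t)/G_1(t,y(t))}$. ∎

*Proof of Theorem 3.* For $n\ge1$, put $T_n=T_{\Phi^nB}$, $\gamma_n=\gamma(\Phi^nB)$ and $x_n=\ell(T_n)$. We have $\gamma_n>0$, because removability is conformally invariant. We also have $\gamma_n\to0$, by (6) and outer regularity. By Proposition 4(b) and Lemma 9, the quantities $\|T_n\|$, $\gamma_n$ and $x_n$ are comparable for large $n$. Moreover $T_{n+1}=\mathcal RT_n$ for large $n$, so $x_{n+1}=x_n+O(x_n^2)$.

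Fix $m$, and let $W^m$ and $p^m$ be the truncations of $W$ and $p$ at degree $m$. Put
$$Z_n=T_n-W^m(x_n)\in\ker\ell,\qquad\varepsilon_n=x_n\|Z_n\|+x_n^{m+1}.$$
By (11) and Taylor's formula,
$$T_{n+1}=W^m(p^m(x_n))+\mathcal LZ_n+O(\varepsilon_n).$$
Applying $\ell$ gives $x_{n+1}=p^m(x_n)+O(\varepsilon_n)$, and hence $Z_{n+1}=\mathcal LZ_n+O(\varepsilon_n)$. In a suitable equivalent norm on $\ker\ell$, there is thus $\theta'<1$ such that, for large $n$,
$$\|Z_{n+1}\|\le\theta'\|Z_n\|+Cx_n^{m+1}.$$
Since $x_{n+1}/x_n\to1$, this implies $Z_n=O(x_n^{m+1})$.

Consequently $x_{n+1}=p(x_n)$ and $\gamma_n=W(x_n)(1,1)$ hold to all orders. The series $W(x)(1,1)=x+\cdots$ is odd. Conjugating $p$ by it produces an odd series with the same cubic coefficient $-\kappa/6$. Therefore $y_n=\gamma_n^{-2}$ satisfies, for every $m$,
$$y_{n+1}=y_n+a+\sum_{j=1}^ma_jy_n^{-j}+O(y_n^{-m-1}),\qquad a=\kappa/3,$$
where the $a_j$ do not depend on $B$. In particular $y_n\sim an$.

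We finish with the classical treatment of such recursions, see [dB58, Chapter 8]. Put $b=a_1/a$ and
$$\Psi_m(y)=y-b\log(y/a)+\sum_{j=1}^md_jy^{-j}.$$
The choice of $b$ cancels the term of order $y_n^{-1}$ in $\Psi_m(y_{n+1})-\Psi_m(y_n)$. The term $d_jy^{-j}$ contributes $-jad_jy_n^{-j-1}$ at leading order. We can therefore choose $d_1,d_2,\dots$ successively so that
$$\Psi_m(y_{n+1})-\Psi_m(y_n)=a+O(n^{-m-2}).$$
Summing gives $\Psi_m(y_n)=a(n+\tau(B))+O(n^{-m-1})$, with $\tau(B)$ independent of $m$. In other words,
$$y_n=a\nu+b\log(y_n/a)-\sum_{j=1}^md_jy_n^{-j}+O(n^{-m-1}).$$
Substituting this relation into itself repeatedly yields the stated expansion. ∎

## 6 Proofs of Lemma 9 and Lemma 10

*Proof of Lemma 9.* The operator $\mathcal L$ is compact, for the same reason as $\mathcal M$. By (T3), $\|\mathcal L^n\|\le\sum_{|w|=n}r_w\le C$, so its unimodular eigenvalues are semisimple. For the first assertion, it remains to show the following: if $\mathcal L\beta=\lambda\beta$ with $|\lambda|=1$, where $\beta$ is a non-zero complex-valued antisymmetric real-bilinear form, then $\lambda=1$ and $\beta$ is a multiple of $\operatorname{Im}W_1$.

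For $f\in X$ and $\zeta,\zeta'\in\mathbb C$, antisymmetry gives $\beta(\zeta f,\zeta'f)=\operatorname{Im}(\bar\zeta\zeta')\,\beta(f,if)$. Choose points $z_w\in K_w$. Since $u\circ\phi_w=u(z_w)+O(r_w)$ on $D$,
$$\lambda^n\beta(u,u')=\sum_{|w|=n}\operatorname{Im}(\bar uu')(z_w)\;\beta\big(\sqrt{\phi_w'},i\sqrt{\phi_w'}\big)+O\Big(\sum_{|w|=n}r_w^2\Big).$$
The error tends to zero, and the weights have bounded total modulus. Taking a weak limit, we find a complex measure $\rho$ on $K$ with $\beta(u,u')=\int\operatorname{Im}(\bar uu')\,d\rho$. Then (T2) gives
$$\lambda^n\beta(u,u')=\int\mathcal P^n\big(\operatorname{Im}(\bar uu')\big)\,d\rho\longrightarrow\operatorname{Im}W_1(u,u')\int\varrho\,d\rho,$$
which proves the claim.

For the second assertion, we have
$$\ell(T_F)=\lim_n\mathcal L^nT_F(1,1)=\lim_n\tfrac12\sum_{|w|=n}e_F\big(\sqrt{\phi_w'}\big).$$
By (5) and Proposition 4(c), each energy in the sum is at least $r_w\gamma(F)/C$ when $\gamma(F)$ is small. Since $\sum_{|w|=n}r_w\ge1/C$, the bound follows. ∎

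*Proof of Lemma 10.* By (11), the coefficient of $x^3$ in $\mathcal R^n(W(x))(1,1)$ is $np_3+W_3(1,1)$. We compute it a second time, using Lemma 5(d) with $T=W(x)$. All words below have length $n$, all series are formal, and constants do not depend on $n$.

We first absorb the diagonal terms of (7). Let $S_wu(z)=T(u,s_{ww}(z,\cdot))$. The kernel $s_{ww}$ does not change when $\phi_w$ is followed by an affine map. Normalised univalent maps on $D_0$ form a compact family, so $|s_{ww}|\le C$ on $D\times D$. The map $C_wf=\sqrt{\phi_w'}\,f\circ\phi_w$ is an isomorphism from $H^\infty(\phi_w(D))$ onto $X$, of norm at most $r_w^{1/2}$. On $H^\infty(\phi_w(D))$, define
$$T_w(f,f')=T\big((I-S_w)^{-1}C_wf,\;C_wf'\big).$$
It has an expansion
$$T_w(f,f')=x\int_{K_w}\bar ff'\,d\mu+x^2V_w(f,f')+x^3V_w'(f,f')+\cdots,$$
where $V_w$ and $V_w'$ have norm $O(r_w)$. The form $V_w$ is complex-bilinear and antisymmetric, because it is the pull-back by $C_w$ of
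$$W_2(u,u')+\iint\overline{s_{ww}(z,\zeta)}\,u(\zeta)u'(z)\,d\mu(\zeta)\,d\mu(z).$$

Take $u=1$ in (7), and write $(I-S_w)u_w=C_wU_w$. The equations become
$$U_w(z)=1+\sum_{w'\ne w}T_{w'}(U_{w'},k_z),\qquad\mathcal R^nT(1,1)=\sum_wT_w(U_w,1).$$
Hence $U_w=1+xh_w+x^2U_{w,2}+\cdots$, where
$$h_w(z)=\int_{K\setminus K_w}k_z\,d\mu,\qquad U_{w,2}(z)=\sum_{w'\ne w}\Big(\int_{K_{w'}}\overline{h_{w'}}\,k_z\,d\mu+V_{w'}(1,k_z)\Big).$$
On $\phi_w(D)$ we have $\int_{K\setminus K_w}k_z\,d\mu(z)=-h_w$. Therefore
$$\sum_w\int_{K_w}U_{w,2}\,d\mu=-\sum_w\Big(\int_{K_w}|h_w|^2d\mu+V_w(1,h_w)\Big),$$
and the coefficient of $x^3$ equals
$$\sum_w\Big(-\int_{K_w}|h_w|^2d\mu+2\operatorname{Re}V_w(h_w,1)+V_w'(1,1)\Big).$$

By (5) and (T3),
$$|h_w(z)-h_w(z')|\le C|z-z'|/r_w\qquad\text{for }z,z'\in\phi_w(D).\tag{12}$$
Since $V_w$ vanishes on pairs of constants, this gives $V_w(h_w,1)=O(r_w)$. We conclude that
$$-np_3=\sum_w\int_{K_w}|h_w|^2d\mu+O(1).\tag{13}$$

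We now integrate Melnikov's identity [Mel95],
$$c(z_1,z_2,z_3)^2=\sum_{\{j,k,l\}=\{1,2,3\}}\frac1{(z_j-z_k)\overline{(z_j-z_l)}},$$
over the triples that define $c_n^2$. The terms in which $z_j$ is alone in its set $K_w$ contribute $6\sum_w\int_{K_w}|h_w|^2d\mu$. The other terms occur when two points $z,z'$ lie in the same $K_w$ and the third point $\zeta$ lies outside it. These four terms add up to
$$2\operatorname{Re}\frac{(z-\zeta)^{-1}-(z'-\zeta)^{-1}}{\bar z-\bar z'},$$
and $\zeta$ has three possible positions in the triple. Hence
$$\frac{c_n^2}6=\sum_w\left(\int_{K_w}|h_w|^2d\mu+\operatorname{Re}\iint_{K_w\times K_w}\frac{h_w(z)-h_w(z')}{\bar z-\bar z'}\,d\mu(z)\,d\mu(z')\right).\tag{14}$$
By (12), the double integral is $O(r_w)$. Comparing with (13) gives $c_n^2=-6p_3n+O(1)$. Since $c_n^2\to\infty$ by (6), we must have $p_3<0$. ∎

## 7 Proof of Equation (2)

Translate the centre of the unit square to the origin, rotate by $\pi/4$, and dilate by $8/(3\sqrt2)$. The measure $\mu$ becomes the law of $Y$, and $\kappa=c_1^2$ is divided by $32/9$.

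Apply (14) with $n=1$. By symmetry, the four summands are equal. The piece centred at $1$ has mass $1/4$, and its normalised measure is the law of $1+Y/4$. On this piece $h_w(1+z/4)=h(z)$. Therefore
$$\frac16\cdot\frac9{32}\,\kappa=4\left(\frac14\,\mathbb E|h(Y)|^2+\frac1{16}\operatorname{Re}\mathbb E\,\frac{h(Y)-h(Y')}{(\bar Y-\bar Y')/4}\right),$$
which is (2). ∎

Truncating the Taylor series of $h$ suggests $\kappa\approx3.03$. We have not certified this value, and it is not used above.

## References

[Bel92] S. R. Bell. *The Cauchy Transform, Potential Theory, and Conformal Mapping*. CRC Press, 1992.

[Bow75] R. Bowen. *Equilibrium States and the Ergodic Theory of Anosov Diffeomorphisms*. Lecture Notes in Math. 470, Springer, 1975.

[Bow79] R. Bowen. Hausdorff dimension of quasi-circles. *Publ. Math. IHÉS* 50, 1979.

[CDD26] A. Chang, D. Dąbrowski and G. Del Nin. Favard length of non-homogeneous random disc-like Cantor sets. arXiv:2609.33557.

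[Dav98] G. David. Unrectifiable 1-sets have vanishing analytic capacity. *Rev. Mat. Iberoamericana* 14, 1998.

[dB58] N. G. de Bruijn. *Asymptotic Methods in Analysis*. North-Holland, 1958.

[Fis69] S. D. Fisher. On Schwarz's lemma and inner functions. *Trans. Amer. Math. Soc.* 138, 1969.

[Gar49] P. R. Garabedian. Schwarz's lemma and the Szegő kernel function. *Trans. Amer. Math. Soc.* 67, 1949.

[Gar70] J. Garnett. Positive length but zero analytic capacity. *Proc. Amer. Math. Soc.* 24, 1970.

[Hin08] M. Hino. Martingale dimensions for fractals. *Ann. Probab.* 36, 2008.

[HS13] C. Hongler and S. Smirnov. The energy density in the planar Ising model. *Acta Math.* 211, 2013.

[JMMR26] K. Jia, L. Mangiapanello, C. Marshall and V. Risner. Nearly sharp uniform projection bounds and superlinear Vitushkin inequalities for deterministic self-similar sets. arXiv:2610.22908.

[Kus89] S. Kusuoka. Dirichlet forms on fractals and products of random matrices. *Publ. Res. Inst. Math. Sci.* 25, 1989.

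[Lég99] J.-C. Léger. Menger curvature and rectifiability. *Ann. of Math.* 149, 1999.

[Mel95] M. S. Melnikov. Analytic capacity: a discrete approach and the curvature of measure. *Sb. Math.* 186, 1995.

[MTV03] J. Mateu, X. Tolsa and J. Verdera. The planar Cantor sets of zero analytic capacity and the local $T(b)$-theorem. *J. Amer. Math. Soc.* 16, 2003.

[PRY19] S. Pouliasis, T. Ransford and M. Younsi. Analytic capacity and holomorphic motions. *Conform. Geom. Dyn.* 23, 2019.

[Rue82] D. Ruelle. Repellers for real analytic maps. *Ergodic Theory Dynam. Systems* 2, 1982.

[RYA20] T. Ransford, M. Younsi and W.-H. Ai. Continuity of capacity of a holomorphic motion. *Adv. Math.* 374, 2020.

[Seg04] G. Segal. The definition of conformal field theory. In *Topology, Geometry and Quantum Field Theory*, Cambridge Univ. Press, 2004.

[Smi74] E. P. Smith. The Garabedian function of an arbitrary compact set. *Pacific J. Math.* 51, 1974.

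[Sub26] Subadditivity of analytic capacity. Preprint, arXiv:2612.12389.

[Sui73] N. Suita. On a metric induced by analytic capacity. *Kōdai Math. Sem. Rep.* 25, 1973.

[Tol03] X. Tolsa. Painlevé's problem and the semiadditivity of analytic capacity. *Acta Math.* 190, 2003.

[YR13] M. Younsi and T. Ransford. Computation of analytic capacity and applications to the subadditivity problem. *Comput. Methods Funct. Theory* 13, 2013.
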